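\documentclass{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\ord}{ord}
\newcommand{\head}[1]{\bigskip\noindent{\bfseries #1}\par\nopagebreak\smallskip}
\newcommand{\para}[1]{\medskip\noindent{\bfseries #1}\ }

\title{An Irrationality Measure for $\zeta_q(4)$ by $q$-WZ determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Eisenstein series $E_4(q)=1+240\zeta_q(4)$ is shown to have irrationality
measure at most $250$ whenever $1/q$ is an integer other than $\pm1$, so that
none of these values is a Liouville number. The proof gives a linear
independence measure for $1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$, and it has an
$\ell$-adic counterpart.
\end{abstract}

\maketitle

\head{0. Introduction:}

For $0<|q|<1$, the $q$-zeta values and the Eisenstein series of weight four are
\begin{align}
\zeta_q(s)&:=\sum_{k=1}^{\infty}\frac{k^{s-1}q^k}{1-q^k}
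 \qquad(s=1,2,\dots),\tag{0.1}\\
E_4(q)&:=1+240\,\zeta_q(4).\tag{0.2}
\end{align}

Suppose that $1/q$ is an integer. The irrationality of $\zeta_q(1)$ goes back
to Erd\H{o}s [E] and Borwein [Bo], and that of $\zeta_q(2)$ to Duverney [D].
Their irrationality measures are less than $2.465$ and $3.894$ respectively, by
Zudilin [Z2] and by Smet and Van Assche [SV]. Nesterenko [N1] proved that
$E_4(q)$ is transcendental. However, the quantitative forms of his theorem
[N2], [Ph] bound $|E_4(q)-a/b|$ from below only by $b^{-\mu(b)}$, where $\mu(b)$
grows like a power of $\log\log b$. To our knowledge it has not been decided,
for any such $q$, whether $E_4(q)$ is a Liouville number. We show that it never
is: its irrationality measure is at most $250$.

This follows from a lower bound for linear forms in
$1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$. Linear independence results of this kind
were asked for by Zudilin [Z1]. Postelmans and Van Assche [PV] treated
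$1,\zeta_q(1),\zeta_q(2)$, and the span of the odd $q$-zeta values is studied in
[KRZ] and [JM]. For the ordinary numbers $1,\zeta(3),\zeta(4)$, see Lai [L].

We use a closed 1-form, its potential and a mollifier, as Amdeberhan and
Zeilberger [AZ] did for $\zeta_q(1)$ and Koizumi and Yokoi [KY] for other
$q$-series. Those authors sum the mollified potential, whereas we take its
determinant. Determinants were applied to $q$-series by B\'ezivin [Be] and
Zudilin [Z3], and their cyclotomic factors were exploited in [KRVZ]. They are
also the tool in Fauzan's proof [F] that $\zeta(5)$ is irrational. Our
non-vanishing lemma is a multipoint $q$-version of an argument of Fischler,
Lai, Sprang and Zudilin [FLSZ, \S5].

\smallskip
The \emph{irrationality measure} of an irrational $\xi$ is the supremum of those
$\mu$ for which $|\xi-a/b|<\max(|a|,|b|)^{-\mu}$ holds for infinitely many
fractions $a/b$.

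Throughout, $p:=1/q$. The constants in $O(\cdot)$ depend only on $q$.

$\Phi_m$ is the $m$-th cyclotomic polynomial, $\varphi(m)$ is its degree,
$\binom rj_p$ is the Gaussian binomial coefficient, and $\partial:=z\,d/dz$.

An expression $F\,\delta i+G\,\delta j$ is a \emph{closed 1-form} when
$F(i,j+1)-F(i,j)=G(i+1,j)-G(i,j)$. A \emph{potential} for it is a function whose
forward differences in $i$ and $j$ are $F$ and $G$.

\head{1. A scheme for bounding the irrationality measure of $\zeta_q(4)$:}

In this section $p$ is an integer with $|p|\ge2$. Fix integers $a_2,a_3,a_4$,
not all zero, of absolute value at most $H$, and put
\[
w(k):=a_2k+a_3k^2+a_4k^3,\qquad f_k:=\frac{w(k)}{p^k-1}\quad(k\ne0),
\]
\[
\xi:=\sum_{k\ge1}f_k=a_2\zeta_q(2)+a_3\zeta_q(3)+a_4\zeta_q(4).
\]
Since $w(0)=0$, the rational function $W(z):=w(\partial)\frac1{1-z}$ has the two
expansions
\begin{equation}
W(z)=\sum_{k\ge1}w(k)z^k,\qquad W(1/z)=-\sum_{k\ge1}w(-k)z^k\qquad(|z|<1).
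\tag{1.0.1}
\end{equation}
It has exactly one pole on the Riemann sphere, at $z=1$, and $(1-z)^4W(z)$ is a
polynomial of degree at most $3$ with integer coefficients.

\para{1.1.} We work with the 1-form
\[
\omega=f_{i+1}q^{(i+1)j}\,\delta i+\Bigl(\sum_{k>i}w(k)q^{k(j+1)}\Bigr)\delta j.
\]
It is closed, both differences being equal to $-w(i+1)q^{(i+1)(j+1)}$.

\para{1.2.} The potential that vanishes at the origin is
\[
c(i,j)=y_j+\sum_{k=1}^{i}f_kq^{kj},\qquad\text{where}\qquad
y_j:=\sum_{r=1}^{j}W(q^r).
\]
From $\xi=\sum_{k,r\ge1}w(k)q^{kr}$ we get
\begin{equation}
\xi-c(i,j)=\sum_{k>i}\sum_{r>j}w(k)q^{kr}.\tag{1.2.1}
\end{equation}

\para{1.3.} As mollifier we take $p^{ij}$. Its values form the Vandermonde
matrix $V=(p^{ij})_{0\le i,j<n}$, and
\begin{equation}
\det V=\prod_{0\le i<j<n}(p^j-p^i),\qquad |\det V|=|p|^{n^3/3+O(n^2)}.
\tag{1.3.1}
\end{equation}

\para{1.4.} For $n\ge1$, let
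\[
M_n(x):=\bigl(p^{ij}(x-c(i,j))\bigr)_{0\le i,j<n}
\qquad\text{and}\qquad D_n(x):=\frac{\det M_n(x)}{\det V}.
\]
Let $Y$ be the diagonal matrix with entries $y_0,\dots,y_{n-1}$. Let $T$ have
entries $T_{iu}=f_{i-u}$ for $u<i$, and $0$ otherwise. Then
\begin{equation}
M_n(x)=V(xI-Y)-TV,\qquad D_n(x)=\det(xI-Y-V^{-1}TV).\tag{1.4.1}
\end{equation}
We will show that $D_n(x)$ is often non-zero, that it is small when $x$ is close
to $\xi$, and that its denominator is not too large when $x$ is an integer.

\para{1.5. Lemma 1:} \emph{For every $x\in\mathbb C$, any eight consecutive
positive integers include an $n$ with $D_n(x)\ne0$.}

\para{Proof:} The formal series $f(z):=\sum_{k\ge1}f_kz^{-k}$ and the numbers
$x_j:=x-y_j$ satisfy the same difference equation:
\begin{equation}
f(z)-f(pz)=W(q/z),\qquad x_j-x_{j+1}=W(q/p^j).\tag{1.5.1}
\end{equation}
No rational function $\rho$ satisfies $\rho(z)-\rho(pz)=W(q/z)$. Indeed, the
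right side has the single pole $z=q$, so $\rho$ would have a pole in
$p^{\mathbb Z}$. If $p^a$ and $p^b$ were such poles with the least and the
greatest exponent, the left side would have the two poles $p^{a-1}$ and $p^b$.
In particular $f$ is not rational.

Suppose that $D_n(x)=0$, and let $(b_0,\dots,b_{n-1})\ne0$ be in the left kernel
of $M_n(x)$. Put $B(z)=\sum b_iz^i$, and let
$A(z)=\sum_ib_i\sum_{k=1}^if_kz^{i-k}$ be the polynomial part of $Bf$. Writing
$\deg$ for the highest exponent in a Laurent series in $1/z$, we have
\begin{equation}
\deg B<n,\qquad \deg(Bf-A)<0,\qquad A(p^j)=x_jB(p^j)\quad(0\le j<n).\tag{1.5.2}
\end{equation}
If also $D_{n+1}(x)=0$, with corresponding polynomials $A^*,B^*$, then
\[
AB^*-A^*B=B(B^*f-A^*)-B^*(Bf-A)
\]
has degree less than $n$. It vanishes at $1,p,\dots,p^{n-1}$, so it is zero.
Along a run of consecutive $n$ with $D_n(x)=0$, the function $\rho:=A/B$
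therefore stays the same, and so does the integer $N:=-\deg(f-\rho)$.

For $n$ in this run, (1.5.2) gives $\deg B\le\min(n,N)-1$. The polynomial
\begin{align*}
C(z)&:=(z-q)^4\bigl[A(z)B(pz)-A(pz)B(z)-W(q/z)B(z)B(pz)\bigr]\\
&\phantom{:}=(z-q)^4B(z)B(pz)\bigl[\rho(z)-\rho(pz)-W(q/z)\bigr]
\end{align*}
is not zero. By (1.5.1) and (1.5.2), it has degree at most $4+2\deg B-N$ and
vanishes at $p^j$ for $0\le j\le n-2$. Hence $n-1\le2+2\min(n,N)-N$, that is,
$|n-N|\le3$. The run has at most seven members. \qed

\para{1.6. Lemma 2:} \emph{Uniformly for $x\in\mathbb C$,}
\begin{equation}
|D_n(x)|\le|p|^{O(n^2)}\max_{0\le t\le n}|x-\xi|^{n-t}H^t|p|^{-7t^3/12}.
\tag{1.6.1}
\end{equation}

\para{Proof:} Let $\alpha_1,\dots,\alpha_t$ be distinct non-negative integers,
and let $\beta_1,\dots,\beta_t$ be non-negative integers among which no value
occurs more than $h$ times. The rearrangement inequality gives
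\begin{equation}
\sum_{a=1}^t\alpha_a\beta_a\ge\sum_{a=0}^{t-1}(t-1-a)\lfloor a/h\rfloor
=\frac{t^3}{6h}+O(t^2).\tag{1.6.2}
\end{equation}
For $h=1$ the middle sum is exactly $\binom t3$.

By (1.2.1) we have $M_n(x)=(x-\xi)V+S$, where
\[
S_{ij}=\sum_{k,r\ge1}w(k+i)\,q^{ir+rk+kj}.
\]
Write $w(k+i)=\sum_{\nu=0}^3i^\nu w_\nu(k)$, so that the $w_\nu(k)$ are integers
with $|w_\nu(k)|\le6Hk^3$. Then $S=S'S''S'''$, with
\[
S'_{i,(r,\nu)}=i^\nu q^{ir},\qquad S''_{(r,\nu),k}=w_\nu(k)q^{rk},\qquad
S'''_{k,j}=q^{kj}.
\]
Among distinct pairs $(r,\nu)$, each $r$ occurs at most four times. By (1.6.2),
the minors of order $t$ of $S'$ and of $S'''$ are at most
\[
t!\,n^{3t}|q|^{t^3/24+O(t^2)}\qquad\text{and}\qquad t!\,|q|^{t^3/6+O(t^2)}
\]
in absolute value. For $S''$, write $rk=(r-1)(k-1)+(r+k-1)$ and apply (1.6.2) to
the first term. The absolute values of all the minors of order $t$ of $S''$ then
add up to at most
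\[
|q|^{t^3/24+O(t^2)}\Bigl(24H\sum_{k,r\ge1}k^3|q|^{r+k-1}\Bigr)^t.
\]
Apply the Cauchy--Binet formula with $k,r\le K$, and let $K\to\infty$. As
$\frac1{24}+\frac1{24}+\frac16=\frac14$, every minor of order $t$ of $S$ is at
most $H^t|p|^{-t^3/4+O(n^2)}$ in absolute value.

Since $ij\le(i^2+j^2)/2$, the minors of order $n-t$ of $V$ are at most
$n!\,|p|^{(n^3-t^3)/3}$ in absolute value. Now $\det((x-\xi)V+S)$ is a sum of at
most $4^n$ terms. Each is $\pm(x-\xi)^{n-t}$ times a minor of order $t$ of $S$
times the complementary minor of $V$. Dividing by $\det V$ and using (1.3.1), we
obtain (1.6.1), because $\frac13+\frac14=\frac7{12}$. \qed

\para{1.7.} In this subsection $p$ is an indeterminate and $x$ is an integer, so
that $D_n(x)\in\mathbb Q(p)$. For $m\ge1$ we write $\ord_m$ for the order at
$\Phi_m(p)$. The order of $p^a-p^b$, for $a\ne b$, is $1$ if $m\mid a-b$ and is
$0$ otherwise. Consequently
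\begin{equation}
\ord_mf_k\ge\begin{cases}0,&1\le k<m,\\-1,&k\ge m,\end{cases}
\qquad
\ord_m(x-y_j)\ge\begin{cases}0,&j<m,\\-4,&j\ge m.\end{cases}
\tag{1.7.1}
\end{equation}

\para{Lemma 3:} \emph{Let $R(z)=\sum_{k\ge1}R_kz^k\in\mathbb Q(p)[z]$. If
$\ord_mR(p^r)\ge v$ for all large integers $r$, then
$\ord_m\sum_kR_kf_k\ge v-3$.}

\para{Proof:} Substitute $p=\eta e^{\varepsilon/m}$, where $\eta$ is a primitive
$m$-th root of unity. Then $\ord_m$ becomes the order in
$\mathbb C((\varepsilon))$. For integers $r$ and $u$,
\[
R(p^{r+mu})=\sum_{\nu\ge0}\frac{u^\nu}{\nu!}\,
\varepsilon^\nu(\partial^\nu R)(p^r).
\]
Fix $r$. The coefficient of each power of $\varepsilon$ on the right is a
polynomial in $u$. For the powers below $\varepsilon^v$ it vanishes at all large
integers $u$, and hence identically. It follows that
$\ord_m(\partial^\nu R)(p^r)\ge v-\nu$ for all $r$ and $\nu$.

With the Bernoulli numbers $B_\nu$,
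\[
\frac1{p^k-1}=\frac1{e^{k\varepsilon}-1}\sum_{r=0}^{m-1}p^{kr}
=\sum_{r=0}^{m-1}\sum_{\nu\ge0}\frac{B_\nu}{\nu!}(k\varepsilon)^{\nu-1}p^{kr}.
\]
Multiplying by $R_kw(k)$ and summing over $k$ gives
\[
\sum_kR_kf_k=\sum_{s=2}^4a_s\sum_{r=0}^{m-1}\sum_{\nu\ge0}\frac{B_\nu}{\nu!}\,
\varepsilon^{\nu-1}(\partial^{\nu+s-2}R)(p^r).
\]
Here $\nu+s-2\ge0$, so each term has order at least $v+1-s\ge v-3$. \qed

\para{Lemma 4:} \emph{Put
\[
e_m:=\min(4n,\;5n-4m,\;6n-6m),\qquad
\Omega_n:=\prod_{m=1}^{n-1}\Phi_m(p)^{e_m}.
\]
Then $\Omega_nD_n(x)\in\mathbb Z[p]$.}

\para{Proof:} By its definition, $D_n(x)$ is an element of $\mathbb Z[p]$ divided
by a product of powers of $p$ and of the $\Phi_m(p)$ with $m<n$. These
polynomials are monic. So it suffices to show that $D_n(x)$ has no pole at $p=0$
and that $\ord_mD_n(x)\ge-e_m$ for $m<n$.

\smallskip
(a) \emph{The point $p=0$.} The second expansion in (1.0.1) gives, in
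$\mathbb Z[[p]]$,
\[
y_j=-\sum_{k\ge1}w(-k)\sum_{r=1}^jp^{kr}=-\sum_{k\ge1}f_{-k}\,(1-p^{kj}).
\]
Therefore
\begin{equation}
M_n(x)_{ij}=\sum_{u\ge0}\gamma_{iu}\,p^{uj},\qquad
\gamma_{ii}=x+\sum_{k\ge1}f_{-k},\qquad\gamma_{iu}=-f_{i-u}\quad(u\ne i).
\tag{1.7.2}
\end{equation}
The $\gamma_{iu}$ lie in $\mathbb Z[[p]]$, tend to $0$ there as $u\to\infty$, and
do not depend on $j$. By linearity in the rows,
\begin{equation}
\det M_n(x)=\sum_{u_0,\dots,u_{n-1}\ge0}\gamma_{0,u_0}\cdots\gamma_{n-1,u_{n-1}}
\det\bigl(p^{u_ij}\bigr)_{0\le i,j<n}.\tag{1.7.3}
\end{equation}
Only distinct $u_i$ contribute, so (1.6.2) shows that every term is divisible by
$p^{\binom n3}$. This is the exact power of $p$ in $\det V$.

\smallskip
(b) \emph{The range $n/2<m<n$.} Multiply the rows of $M_n(x)$ with $i\ge m$ by
$\Phi_m$, and the columns with $j\ge m$ by $\Phi_m^4$. By (1.7.1) no entry has a
pole at $\Phi_m$ any longer, so $\ord_m\det M_n(x)\ge-5(n-m)$. As
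$\ord_m\det V=n-m$, we get $\ord_mD_n(x)\ge-6(n-m)$.

\smallskip
(c) \emph{The range $n/4<m\le n/2$.} Sort the indices $0\le j<n$ into the $m$
residue classes modulo $m$. A class has $h$ members, where $1\le h\le4$, and it
contributes $\binom h2$ to $\ord_m\det V$.

Let $V_j$ be column $j$ of $V$. Column $j$ of $M_n(x)$ is $(x-y_j)V_j-TV_j$.
Expand the determinant by linearity in the columns with $j\ge m$, and consider
one of the resulting determinants. Suppose that, in a class with $h$ members,
the summand $(x-y_j)V_j$ has been chosen $t$ times. Then $t\le h-1$, since one
member of the class is less than $m$.

The $t$ scalars $x-y_j$ have total order at least $-4t$. Replace the $t$ columns
$V_j$ by their successive divided differences with respect to the nodes $p^j$.
This leaves columns with entries in $\mathbb Z[p]$ and extracts the product of
the differences of these nodes, which has order $\binom t2$. The other $h-t$
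columns of the class have entries of order at least $-1$. So the class
contributes at least $\binom t2-3t-h$. This decreases for $0\le t\le3$, and at
$t=h-1$ it equals $\binom h2-5h+4$. Summing over the classes and subtracting
$\ord_m\det V$, we get $\ord_mD_n(x)\ge-5n+4m$.

\smallskip
(d) \emph{The range $m\le n/4$.} By (1.4.1) and (1.7.1), the bound $-4n$ will
follow if every entry of $V^{-1}TV$ has order at least $-4$. Row $j$ of $V^{-1}$
consists of the coefficients of the Lagrange polynomial
\[
L_j(z)=\prod_{0\le i<n,\ i\ne j}\frac{z-p^i}{p^j-p^i}.
\]
Since $(TV)_{ij'}=\sum_{k=1}^if_kp^{(i-k)j'}$, it follows that
\[
(V^{-1}TV)_{jj'}=\sum_kR_kf_k,\qquad\text{where}\qquad
R(z)=\sum_{k\ge1}R_kz^k=z\,\frac{L_j(z)-L_j(p^{j'})}{z-p^{j'}}.
\]
Now $L_j(p^{j'})$ is $0$ or $1$, and for $r\ge n$
\[
L_j(p^r)=(-1)^{n-j-1}p^{\binom{n-j}2}\binom rj_p\binom{r-j-1}{n-j-1}_p
\in\mathbb Z[p].
\]
Hence $\ord_mR(p^r)\ge-1$ for $r\ge n$, and Lemma 3 finishes the proof. \qed

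\para{1.8.} Let $p$ be an integer again. The product formula for $\Phi_m$ gives
$\log|\Phi_m(p)|=\varphi(m)\log|p|+O(1)$. Integrating Mertens' estimate
$\sum_{m\le y}\varphi(m)=3y^2/\pi^2+O(y\log y)$ gives
\[
\sum_{m\le y}(y-m)\varphi(m)=\frac{y^3}{\pi^2}+O(y^2\log y).
\]
With $u_+=\max(u,0)$ we have $e_m=6(n-m)-2(\frac n2-m)_+-4(\frac n4-m)_+$, and so
\begin{equation}
\sum_{m<n}e_m\varphi(m)=\kappa n^3+O(n^2\log n),\qquad
\kappa=\frac{6-\frac14-\frac1{16}}{\pi^2}=\frac{91}{16\pi^2}=0.57626\ldots
\tag{1.8.1}
\end{equation}
In particular $|\Omega_n|=|p|^{\kappa n^3+O(n^2\log n)}$.

Put $\delta=7/1000$. As $7/12=0.58333\ldots$, we have $\kappa+\delta<7/12$. The
function
\[
g(\tau):=\kappa+\delta-250\,\delta\,(1-\tau)-\tfrac7{12}\tau^3
\]
has derivative $\frac74(1-\tau^2)$, whence
\begin{equation}
g(\tau)\le g(1)=\kappa+\delta-\tfrac7{12}<0\qquad(0\le\tau\le1).\tag{1.8.2}
\end{equation}

\para{Lemma 5:} \emph{If $H$ exceeds a bound depending only on $q$, then
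$|x-\xi|>H^{-249}$ for every integer $x$.}

\para{Proof:} Suppose that $|x-\xi|\le H^{-249}$. Let $n_0$ be the least positive
integer with $|p|^{\delta n_0^2}\ge H$. Lemma 1 provides an $n$ with
$n_0\le n\le n_0+7$ and $D_n(x)\ne0$, and then $H=|p|^{\delta n^2+O(n)}$. By
Lemma 4, $\Omega_nD_n(x)$ is a non-zero integer. So Lemma 2, (1.8.1) and (1.8.2)
give
\[
1\le|\Omega_nD_n(x)|
\le|p|^{\kappa n^3+O(n^2\log n)}\max_{0\le t\le n}H^{n-250(n-t)}|p|^{-7t^3/12}
\le|p|^{g(1)n^3+O(n^2\log n)}.
\]
This bounds $n$, and hence $H$, in terms of $q$. \qed

\medskip
Since $H$ may be taken as large as we please, $\xi$ is never an integer. Also
$bE_4(q)-a=(b-a)+240b\,\zeta_q(4)$. We arrive at:

\para{Theorem 1:} \emph{Let $1/q$ be an integer other than $\pm1$. There is an
$H_0(q)$ such that
\[
|a_0+a_2\zeta_q(2)+a_3\zeta_q(3)+a_4\zeta_q(4)|>H^{-249}
\]
whenever $H\ge H_0(q)$ and $a_0,a_2,a_3,a_4$ are integers with
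$0<\max(|a_2|,|a_3|,|a_4|)\le H$. In particular,
$1,\zeta_q(2),\zeta_q(3),\zeta_q(4)$ are linearly independent over $\mathbb Q$,
and $\zeta_q(4)$ and $E_4(q)$ have irrationality measure at most $250$.}

\para{Remark 1:} Summing $\omega$ along the staircase
$(n-1,n-1)\to(n-1,n)\to(n,n)$, with $w(k)=k^3$, recovers a rapidly convergent
series of Clausen's type:
\[
\zeta_q(4)=\sum_{n=1}^{\infty}q^{n^2}\left(n^3\,\frac{1+q^n}{1-q^n}
+\frac{3n^2q^n}{(1-q^n)^2}+\frac{3nq^n(1+q^n)}{(1-q^n)^3}
+\frac{q^n(1+4q^n+q^{2n})}{(1-q^n)^4}\right).
\]

\head{2. A scheme for the $\ell$-adic values of $\zeta_q(4)$:}

Now let $\ell$ be a prime and $q=\pm\ell^a$ with $a\ge1$. The series (0.1)
converge in $\mathbb Q_\ell$, and $E_4(q)$ is the invariant $c_4$ of the Tate
curve with parameter $q$. Put $P:=\ell^a$, so that $|p|_\ell=P$ and $|p|=1/P$.

\para{2.1.} The 1-form, the potential, the mollifier and $D_n(x)$ are those of
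\textbf{1.1--1.4}, with $\xi\in\mathbb Q_\ell$. Lemma 1 remains true, since its
proof needs only that the powers of $p$ are distinct. Lemma 4 shows that
$\Omega_nD_n(x)\in\mathbb Z[1/\ell]$ for every integer $x$.

\para{2.2.} The proof of Lemma 2 applies with $|\cdot|_\ell$ in place of
$|\cdot|$, and the ultrametric inequality removes all the integer factors. The
minors of order $t$ of $S$ are at most $P^{-t^3/4+O(t^2)}$, those of order $n-t$
of $V$ are at most $P^{(n^3-t^3)/3}$, and $|\det V|_\ell=P^{n^3/3+O(n^2)}$.
Moreover $|\Phi_m(p)|_\ell=P^{\varphi(m)}$. With (1.8.1), this gives
\begin{equation}
|\Omega_nD_n(x)|_\ell\le P^{\kappa n^3+O(n^2\log n)}
\max_{0\le t\le n}|x-\xi|_\ell^{\,n-t}P^{-7t^3/12}.\tag{2.2.1}
\end{equation}

\para{2.3. Lemma 6:} \emph{If $x$ is an integer with $|x|\le H$, then
$|\Omega_nD_n(x)|\le H^nP^{O(n^2)}$.}

\para{Proof:} As $|p|\le\frac12$, the expansions (1.7.2) and (1.7.3) converge
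absolutely in $\mathbb R$, and $\sum_u|\gamma_{iu}|=O(Hn^4)$ for $i<n$. By
(1.6.2), each determinant on the right of (1.7.3) is at most
$n!\,|p|^{\binom n3}$ in absolute value. Finally,
$|\det V|\ge2^{-n^2}|p|^{\binom n3}$, $\log|\Phi_m(p)|=O(1)$, and
$\sum e_m\le4n^2$. \qed

\para{Lemma 7:} \emph{If $H$ exceeds a bound depending only on $q$, then
$|x-\xi|_\ell>H^{-250}$ for every integer $x$ with $|x|\le H$.}

\para{Proof:} Suppose not. As in Lemma 5, choose $n$ with $D_n(x)\ne0$ and
$H=P^{\delta n^2+O(n)}$. Every non-zero $y\in\mathbb Z[1/\ell]$ satisfies
$|y|\,|y|_\ell\ge1$. So Lemma 6, (2.2.1) and (1.8.2) give
\[
1\le|\Omega_nD_n(x)|\,|\Omega_nD_n(x)|_\ell\le P^{g(1)n^3+O(n^2\log n)},
\]
which is false for large $H$. \qed

\medskip
This establishes:

\para{Theorem 2:} \emph{Let $q=\pm\ell^a$, with $\ell$ prime and $a\ge1$. Then
$1,\zeta_q(2),\zeta_q(3),\zeta_q(4)\in\mathbb Q_\ell$ are linearly independent
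over $\mathbb Q$. For large $H$, every non-zero integer linear form in them with
coefficients at most $H$ in absolute value has $\ell$-adic absolute value greater
than $H^{-250}$. In particular, $\zeta_q(4)$ and $E_4(q)$ have $\ell$-adic
irrationality measure at most $250$.}

\para{Remark 2:} The true measure is presumably $2$. The condition $w(0)=0$ is
used in Lemma 3 and in part (a) of Lemma 4, which is why $\zeta_q(1)$ is absent
from both theorems. For $w$ of degree four the same estimates lower $7/12$ to
$17/30$ and raise $\kappa$ to about $0.68$. So they prove nothing about
$\zeta_q(5)$, nor about the Eisenstein series of weight six.

\end{document}
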